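\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\Assert}{\textbf{Assertion}: }
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Av}{Av}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
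\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Kottwitz's nearby cycles conjecture in positive depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kottwitz's Conjecture says that the trace of Frobenius on the nearby cycles of a parahoric local model comes from the Bernstein center. This paper proves the same for nearby cycles with coefficients of arbitrarily large depth. Let $\rho$ be an irreducible representation of a parahoric subgroup that has depth zero, contains one of Yu's characters, or contains an epipelagic character. For every cocharacter, the trace function with coefficients in $\rho$ is, point by point, a Fargues--Scholze excursion operator applied to the Shintani lift of the character of $\rho$. For tame groups with $p$ prime to the order of the Weyl group, this reaches every Bernstein component. For arbitrary $\rho$ the formula is shown to be false.
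\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the cohomology of the Milnor fibers of a local model, with coefficients in the local systems that encode level structure deeper than parahoric.

\subsection*{Historical background and motivation}

At a prime of bad reduction, the Langlands--Kottwitz method needs the trace of Frobenius on the stalks of nearby cycles. At parahoric level this trace lies in a Hecke algebra, and Kottwitz conjectured that it is an explicit central element. Haines and Ng\^o \cite{HN} proved this for $\mathrm{GL}$ and $\mathrm{GSp}$, and Gaitsgory \cite{Ga} proved an analogue in equal characteristic. The first non-split cases are due to Rostami \cite{Ro}, for unramified unitary similitude groups of even dimension at Iwahori level, and to Pappas and Zhu \cite{PZ}. Haines and Richarz \cite{HRi} treated ramified groups. Ansch\"utz, Gleason, Louren\c{c}o and Richarz \cite{AGLR} settled the parahoric case for all groups, primes and cocharacters.

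At deeper level, Haines and Kottwitz conjecture that the Bernstein center still supplies the test function \cite{Ha}. That conjecture only constrains twisted orbital integrals, and Haines asks for more cases in which the nearby cycles themselves come from the center. This is known at $\Gamma_1(p)$-level in the Drinfeld case \cite{HRa} and for the modular curve \cite{Sc1}. Marazza \cite{Ma} computes the traces on another $\Gamma_1(p)$-local model, and Fu \cite{Fu} studies depth-zero central sheaves for unramified groups under two geometric assumptions. Scholze \cite{Sc2} defines test functions at all levels by deformation spaces, but these are not central in general. I know of no pointwise result in positive depth for general groups.

\subsection*{Subject of this paper and statement of the main theorem}

Let $F/\mathbf{Q}_p$ be finite, with uniformizer $\pi$ and residue field $\F_{q_0}$. Let $C$ be a completed algebraic closure of $F$ and $k$ its residue field. Let $G$ be a connected reductive $F$-group, $\G$ a parahoric model, and $K=\G(O_F)$. Let $\mu$ be a conjugacy class of cocharacters, with reflex field $E$ and associated representation $V$ of $\widehat G\rtimes W_E$. Let $M$ be the Schubert variety of $\mu$ in the $B_{\mathrm{dR}}^+$-Grassmannian over $C$. It is the generic fiber of the local model. Let $d_\mu$ be its dimension and $S$ its intersection complex, normalized to be perverse of weight $0$.

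Fix $r\geq1$ and $\tau\in W_E$ acting on $k$ as the $r$th power of the geometric Frobenius of $F$. Set $q=q_0^r$ and let $F_r/F$ be unramified of degree $r$. Fargues and Scholze \cite{FS} attach a semisimple parameter $\varphi_\Pi$ to each irreducible smooth $\Ql$-representation $\Pi$ of $G(F_r)$. They also construct an element $z$ of the Bernstein center that acts on $\Pi$ by $\tr(\varphi_\Pi(\tau)\mid V)$.

Let $\rho$ be a finite-dimensional smooth representation of $K$. It factors through some $\G(O_F/\pi^n)=H(\F_{q_0})$, where $H$ is the perfect Greenberg transform, a connected group. Let $\sigma_0$ be its Frobenius and $\sigma=\sigma_0^r$. The Lang cover $w\mapsto w\sigma_0(w)^{-1}$ attaches to $\rho$ a local system $L_\rho$ on $H$. Its trace function on $H(\F_q)$ is the Shintani lift
\[
f_\rho\bigl(w\sigma_0(w)^{-1}\bigr)=\tr\rho\bigl(\sigma(w)^{-1}w\bigr),
\]
which I regard as a function on $G(F_r)$ supported on $\G(O_{F_r})$.

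A point of $M$ is represented by some $g\in\G(A_{\mathrm{inf}}[1/\xi])$. Such a $g$ has a specialization in $G(\breve F)$ and a reduction $\overline g\in H(C^\flat)$. For $\delta\in G(F_r)$, the points $(g,\overline g)$ with $g$ specializing to $\delta$ form an open subspace $X_\delta$ of $M\times H$, the \emph{Milnor fiber} (see \S\ref{Smodel}). The trace function is
\[
\phi_\rho(\delta)=\tr\bigl(\tau\mid R\Gamma(X_\delta,S\boxtimes L_\rho)\bigr).
\]
For trivial $\rho$ one can take $n=0$. Then $X_\delta$ is the tube of $\delta$ in the local model, and when that model is a scheme the cohomology of $X_\delta$ is the usual stalk of nearby cycles \cite{Be}. In general $g$ is the Frobenius matrix of a deformation of the shtuka $\delta$, and $L_\rho$ is the local system attached to $\rho$ and the Tate module (compare \cite{Gl}). So $\phi_\rho$ is the local model form of the test function of \cite{Sc2}.

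Say that $\rho$ has \emph{semisimple type} if each irreducible constituent
\begin{itemize}
\item is trivial on the pro-unipotent radical of $K$, or
\item contains a Yu character \cite{Yu}, of any depth, or
\item contains an epipelagic character \cite{RY}.
\end{itemize}
The last two notions, recalled in \S\ref{Stypes}, presuppose that $G$ splits over a tame extension.

\begin{maintheorem}
\begin{enumerate}
\item For all $\rho$ and $\delta$, the cohomology of $X_\delta$ with coefficients in $S\boxtimes L_\rho$ is finite-dimensional.
\item If $\rho$ has semisimple type then, as functions on $G(F_r)$,
\begin{equation}\label{Emain}
\phi_\rho=(-1)^{d_\mu}\,z*f_\rho .
\end{equation}
In particular $\phi_\rho$ is central, in the sense that $\phi_\rho*h*f_\rho=f_\rho*h*\phi_\rho$ for all $h\in C_c^\infty(G(F_r))$.
\item Some hypothesis on $\rho$ is necessary. If $G$ is split, $\mu$ is not central and $r=1$, then \eqref{Emain} fails for the regular representation of $\G(O_F/\pi^n)$ for all large $n$.
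\end{enumerate}
\end{maintheorem}

For trivial $\rho$, the function $f_\rho$ is the unit of the parahoric Hecke algebra, and averaging over $\tau$ gives the semisimple trace. So (2) contains the Main Theorem of \cite[\S8]{Ro} and its Corollary. In spite of (3), the new cases determine the Haines--Kottwitz test function at every level. One can arrange $r=1$ by replacing $F$ with $F_r$.

\begin{corollary}
Suppose that $r=1$, that $G$ splits over a tame extension, and that $p$ does not divide the order of the absolute Weyl group. For every irreducible smooth $\Pi$ there are $\G$ and $\rho$ of semisimple type with
\[
\Pi(f_\rho)\neq0\qquad\text{and}\qquad \Pi(\phi_\rho)=(-1)^{d_\mu}\tr(\varphi_\Pi(\tau)\mid V)\,\Pi(f_\rho).
\]
Every $h\in C_c^\infty(G(F))$ is a finite sum $\sum h_i*f_{\rho_i}*h_i'$ for such pairs $(\G_i,\rho_i)$, and then $z*h=(-1)^{d_\mu}\sum h_i*\phi_{\rho_i}*h_i'$.
\end{corollary}

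Two things are not proved here. I do not know whether the Corollary holds for small $p$ or wild groups, although Theorem \ref{Tsteady} has no hypothesis on $G$ or $p$. Also, centrality is proved for trace functions only: no commutativity constraint on sheaves is constructed.

\subsection*{Brief outline of this paper}

\textbf{In \S\ref{Snotation}}, I fix notation. \textbf{In \S\ref{Smodel}}, I define the Milnor fibers, a tube around the diagonal, and an acyclic space $U$ of pairs of legs that joins the diagonal to the graph of Frobenius. \textbf{In \S\ref{Ssteady}}, I call a complex \emph{steady} if the cohomology of its translates on Milnor fibers is constant along $U$, and give a criterion for this. \textbf{In \S\ref{Strace}}, I move the class of the diagonal along $U$ and show that its integral over the graph of Frobenius is the trace function. \textbf{In \S\ref{Sexcursion}}, I pair that class with one coming from $\Bun_G$. The pairing is constant on $U$, and its values at the two ends are the two sides of \eqref{Emain}. \textbf{In \S\ref{Stypes}}, I show that types give steady complexes. \textbf{In \S\ref{Sproof}}, I prove the Main Theorem and the Corollary.

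The comparison in \S\ref{Sexcursion} is modelled on the theorem ``$S=T$'' of V.~Lafforgue \cite{La} and its $p$-adic versions at hyperspecial and Iwahori level \cite{XZ,Wu,YZ}. Nearby cycles with several legs at deep level were used in equal characteristic by Genestier and Lafforgue \cite{GeLa}. The contraction argument in \S\ref{Strace} follows an idea of Fujiwara \cite{Fj}. The vanishing in \S\ref{Stypes} resembles the cleanness results of Bezrukavnikov and Chan \cite{BC}, and Proposition \ref{Poccurs} adapts the Springer-resolution argument of Mirkovi\'c and Vilonen \cite{MV}.

\section{Notation and conventions}\label{Snotation}

For a perfect $k$-algebra $A$, let $W(A)$ be the ring of $O_F$-Witt vectors, so that $H(A)=\G(W(A)/\pi^n)$. The $q$-power Frobenius of $W(A)$ is also called $\sigma$. Let $K_r=\G(O_{F_r})$ and let $K_{r,n}$ be the kernel of $K_r\to H(\F_q)$. Fix a closed embedding of $\G$ into a special linear group, so that its points are matrices.

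Spaces are v-sheaves on perfectoid spaces over $k$, with the six operations of \cite{ECD}. A \emph{geometric point} is a space $\Spa(C',O')$, with $C'$ algebraically closed and $O'$ its ring of integers. The residue field $k'$ can be lifted to a subfield of $O'$ containing $k$. Set $H^\diamondsuit(R,R^+)=H(R)$. Let $\widehat H\subset H^\diamondsuit$ be the open subgroup whose geometric points lie in $H(O')$ and reduce to $1\in H(k')$.

A \emph{leg} is a map $t:\Spa(R,R^+)\to\Spd C$. The same letter denotes the image of $\pi^\flat\in C^\flat$ in $R$, and $\xi=\pi-[t]$. Let $\sigma$ act on $\Spd C$ through the $k$-linear automorphism $c\mapsto\tau(c)^q$ of $C^\flat$. It replaces the ideal $(\xi)$ by $(\sigma\xi)$. It lifts to $M$ by $g\mapsto\sigma(g)$, and descent to $E$ gives $\Phi:\sigma^*S\cong S$. Absolute Frobenius acts trivially on \'etale cohomology, so $\Phi\circ\sigma^*$ is the usual action of $\tau$.

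Let $\ell\ne p$, let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbf Q_\ell$, and let $\Lambda$ be a finite quotient of $\mathcal O$. In \S\S\ref{Smodel}--\ref{Sexcursion} the coefficients are $\Lambda$, and $S$ is the Satake sheaf of a lattice in $V$. Constructible complexes are assumed to have finite Tor-dimension. Fix a character $\psi$ of $F$ that is trivial on $\pi O_F$ and not on $O_F$, and let $\LL_\psi$ be the associated Artin--Schreier sheaf.

All complexes on diamonds below are bounded and overconvergent, so isomorphisms can be tested at geometric points. Overconvergence is preserved by $Rf_*$ for quasicompact quasiseparated $f$. It is preserved by $Rf_!$ for the partially proper maps that occur, whose sources are increasing unions of differences of proper spaces.

Let $A$ be universally locally acyclic on $X\to\Spd C$, with Verdier dual $A^*$. I use three facts from \cite[\S IV.2]{FS}.
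\begin{itemize}
\item[(D1)] $R\Gamma_c(B,A^*)$ is perfect for every quasicompact open $B\subset X$.
\item[(D2)] $H^0(X,A\otimes\Omega)=\Hom(R\Gamma_c(X,A^*),\Omega)$ for every complex $\Omega$ of $\Lambda$-modules.
\item[(D3)] The pairing $\ev:A\otimes A^*\to\omega_X$ is Verdier dual to a class $\cl_A\in H^0_\Delta(X\times_CX,A\boxtimes A^*)$. The image of $\cl_A$ in $H^0(X,A\otimes R\Gamma_c(X,A^*))$ is the identity under (D2).
\end{itemize}
These apply to $S$, to analytifications of constructible complexes on $H$, and to their external products. Analytification commutes with $\otimes$, $f^*$ and $Rf_!$ \cite[\S27]{ECD}, so it respects $\ev$ and $\cl$.

\section{The enlarged local model}\label{Smodel}

\subsection{Frobenius matrices}

Set $\K(R,R^+)=\G(W(R^\circ))$ and let $\K_n$ be the kernel of reduction modulo $\pi^n$. Let $\widetilde M$ classify a leg together with an element $g\in\G(W(R^\circ)[1/\xi])$ whose class in the Grassmannian lies in $M$.

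\begin{lemma}\label{Ltorsor}
There is an $N_0$ such that $\xi^{N_0}g^{\pm1}$ has entries in $W(R^\circ)$ for all $g\in\widetilde M$. The map $\widetilde M\to M$ is a $\K$-torsor for the v-topology.
\end{lemma}

\begin{proof}
Since $W(R^\circ)/\xi=R^{\sharp\circ}\subset R^\sharp$, one has $W(R^\circ)[1/\xi]\cap B^+_{\mathrm{dR}}=W(R^\circ)$. This gives the bound, and shows that two lifts of a point differ by $\K$.

By Beauville--Laszlo gluing, a geometric point of $M$ defines a $\G$-torsor on the punctured spectrum of $W(O')$, trivialized away from $\xi$. Every torsor under a parahoric on that scheme is trivial \cite[Theorem 1.1]{An}, so the point lifts. In general one may assume that $R^\circ=\prod O_i$ is a product of geometric points. By the uniform bound, lifts $g_i$ assemble to one element $g$. Its class agrees with the given point on a dense set, hence everywhere, because the Grassmannian is separated.
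\end{proof}

Since $\xi$ is a unit in $W(R)$, each $g\in\widetilde M$ has an image $\overline g\in H(R)$. Set
\[
Q=M\times H^\diamondsuit=\widetilde M\times^{\K}H^\diamondsuit,\qquad [g,b]=(g\K,\overline g\,b).
\]
Let $P\subset Q$ be the locus of the points $[g,1]$. Locally on $M$ it is a translate of the integral points of $H$. So it is closed in $Q$ and proper over $\Spd C$.

\subsection{Distance}

Let $t,t'\in R^{\circ\circ}$, the value $0$ being allowed. Let $g\in\G(W(R^\circ)[1/\xi])$ and $g'\in\G(W(R^\circ)[1/\xi'])$. If $\varpi\in R^\circ\cap R^\times$ divides $t$ and $t'$, then $g$ and $g'$ both define points of $G$ over $(W(R^\circ)/[\varpi])[1/\pi]$. Write $g\equiv g'\bmod\varpi$ if these points agree. At a geometric point set
\[
\dist(g,g')=\inf\{\,|\varpi| : g\equiv g'\kappa\bmod\varpi\text{ for some }\kappa\in\K_n\}\leq1 .
\]
This satisfies the ultrametric inequality and $\dist(\sigma g,\sigma g')=\dist(g,g')^q$. It is invariant under simultaneous left or right multiplication by $\K$.

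\begin{lemma}\label{Ldist}
There are finitely many $c_i\in R^\circ$ with $\dist(g,g')=\max(|t|,|t'|,|c_i|)$ at every geometric point. If this is everywhere $\leq|\varpi|$, then $g\equiv g'\kappa\bmod\varpi$ for some $\kappa\in\K_n(R,R^+)$.
\end{lemma}

\begin{proof}
Choose $j$ so that $w=(\xi\xi')^jg^{-1}g'$ is integral. The ring $W(R^\circ)/[\varpi]$ has no $\pi$-torsion. Hence $g^{-1}g'$ reduces to a point of $\G$ over this ring that is trivial modulo $\pi^n$ exactly when $w\equiv\pi^{2j}$ modulo $(\pi^{2j+n},[\varpi])$. This says that $\varpi$ divides the first $2j+n$ Teichm\"uller coefficients of each entry of $w-\pi^{2j}$. Such a point lifts to $\K_n$ because $\G$ is smooth.
\end{proof}

\subsection{An acyclic space of legs}

Let $U\subset\Spd C\times\Spd C$ be the rational subset $|t|\leq|t'|\leq|t|^{1/q}$, viewed over $\Spd C$ through $t$. It has a section $u_0$, where $t=t'$, and a section $u_1$, where $t=\sigma t'$.

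\begin{lemma}\label{Linterval}
Let $Z$ be a locally spatial diamond over $\Spd C$. Let $\mathcal P$ be a bounded overconvergent complex on $Z\times_CU$ that is constant on the fiber $U_{C'}$ over each geometric point of $Z$. \Assert $\mathcal P$ is pulled back from $Z$, and restriction to $Z\times u_0$ or $Z\times u_1$ is an isomorphism on cohomology.
\end{lemma}

\begin{proof}
The space $U_{C'}$ is the limit of the perfected closed annuli with coordinate $\zeta$, where $k((\zeta))$ runs over the finite extensions of $k((\pi^\flat))$ in $C^\flat$. Transition maps multiply $H^1$ by their degree, so $U_{C'}$ is acyclic. By base change \cite[\S17]{ECD}, the map $\mathrm{pr}^*R\mathrm{pr}_*\mathcal P\to\mathcal P$ is therefore an isomorphism at geometric points.
\end{proof}

\subsection{Tubes}

\begin{definition}
The \emph{tube of the diagonal} $\T\subset(Q\times Q)|_U$ consists of the pairs $([g,b],[g',b])$ with $\dist(g,g')<1$. For a perfect $k$-algebra $A$ and $\delta\in G(W(A)[1/\pi])$, the \emph{Milnor fiber} $X_\delta\subset\Spd(A,A)\times Q$ consists of the $[g,1]$ with $\dist(\delta,g)<1$.
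\end{definition}

Note that $b$ need not be integral. Set $\T_\epsilon=\{\dist<|t|^\epsilon\}\subset\T$, where always $\epsilon\in\mathbf Z[1/p]$ and $0<\epsilon<1/q$.

\begin{lemma}\label{Ltubes}
\begin{enumerate}
\item $\T$ and $X_\delta$ are open, and $\dist$ is continuous on them.
\item The fiber of $\T$ over a geometric point $[g,b]$ of the first factor is $X_\delta\,b$, where $\delta$ is the specialization of $g$ to $k'$.
\item Over $u_1$, the pair $(\sigma y,y)$ lies in $\T$ exactly when $y\in X_\delta$ for some $\delta\in G(F_r)/K_{r,n}$. These $X_\delta$ are disjoint, and are empty unless $\pi^{N_0}\delta$ is integral.
\end{enumerate}
\end{lemma}

\begin{proof}
\fbox{1} Write a family v-locally as $([g,b],[g',b'])$. Near a point of $\T$, Lemma \ref{Ldist} with $n=0$ lets one arrange $g\equiv g'\bmod\varpi$ for a pseudo-uniformizer $\varpi$. Then $\T$ is cut out by the open condition $b'b^{-1}\in\widehat H$. Continuity is Lemma \ref{Ldist}. The same argument applies to $X_\delta$.

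\fbox{2} View $\delta$ over $O'$ by lifting $k'$. Then $\dist(g,\delta)<1$, and the ultrametric inequality applies.

\fbox{3} If $y=[g',b]$ and $\sigma y=[g,b]$, then $\sigma(b)b^{-1}$ is integral. The Lang map is finite, so $b$ is integral and may be taken to be $1$. The condition becomes $\dist(\sigma g',g')<1$. By Lang's theorem, this says that the specialization of $g'$ lies in $G(F_r)$ up to the congruence subgroup of level $n$. The last claim follows from Lemma \ref{Ltorsor}.
\end{proof}

\section{Steady complexes}\label{Ssteady}

\begin{center}
\emph{This section finds coefficients for which the cohomology of a Milnor fiber does not change as its leg moves.}
\end{center}

Let $C'$ be a geometric point over $\Spd C$ and let $\delta\in G(W(O')[1/\pi])$. Using $t'$ as its leg, regard $X_\delta$ as a space $f:X_\delta\to U_{C'}$. For a complex $\M$ on $H^\diamondsuit_{C'}$ set
\[
\Psi_\delta(\M)=Rf_!(S^*\boxtimes\M).
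\]
For a constructible complex $N$ on $H_k$ and $a,b\in H(C')$, let $aNb$ be the two-sided translate of $N$. Call it \emph{integral} if $a,b\in H(O')$.

\begin{definition}
$N$ is \emph{steady} if $\Psi_\delta(aNb)$ is constant for all $C'$, $\delta$, $a$ and $b$.
\end{definition}

\begin{prop}\label{Pintegral}
For every constructible $N$ and every integral translate, $\Psi_\delta(aNb)$ is constant.
\end{prop}

\begin{proof}
\fbox{reduction} Lift $a,b$ to $\kappa_1,\kappa_2\in\K$. The automorphism $(m,h)\mapsto(\kappa_1m,ahb)$ preserves the equivariant sheaf $S^*$ and carries $X_\delta$ to $X_{\kappa_1\delta\kappa_2}$. So assume $a=b=1$. Since $X_\delta$ depends only on the specialization of $\delta$, assume also $\delta\in G(W(k')[1/\pi])$.

Then $\Psi_\delta(N)$ is pulled back from a complex $\Psi$ on $\Spd(k',k')\times\Spd C=\Spa L$. Here $L$ is the completed union of the fields $k'((\zeta))$, with $\zeta$ as in Lemma \ref{Linterval}. Its residue field is algebraically closed and its value group is divisible, so its absolute Galois group is pro-$p$. It suffices to show that this group acts trivially on the cohomology of $\Psi$.

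\fbox{triviality} Suppose not. The kernel of the action then lies in an open normal subgroup of index $p$. So there is an $\alpha\in L$, not of the form $\eta^p-\eta$, that takes this form on every connected $B\to\Spa L$ over which $\Psi$ becomes constant. One may assume $\alpha=\sum\alpha_m\zeta^{-m}$, a finite sum over positive $m$ prime to $p$, with $\alpha_m\in k'$. Some $\alpha_{m_0}$ is not in $k$, since $C^\flat$ is algebraically closed.

Put $\alpha_{m_0}$ in a transcendence basis of $k'/k$. Hensel's lemma gives a $k$-homomorphism $i':k'\to\bigcup_jk'[[w^{1/p^j}]]$, congruent to the inclusion $i$, with $i'(\alpha_{m_0})=\alpha_{m_0}+w$. Let $B$ be the perfectoid open unit disc with coordinate $w$ over a completed algebraic closure of $L$. Then $i$ and $i'$ define two maps $B\to\Spa L$ over $\Spd C$. Since $\dist(i\delta,i'\delta)<1$, the two pullbacks of $X_\delta$ are the same open set. Hence $i'^*\Psi=i^*\Psi$, which is constant. It follows that on $B$
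\[
\eta^p-\eta=i'\alpha-i\alpha=\textstyle\sum_{j>0}c_jw^j
\]
has a solution. The exponents of the right side have bounded denominators. So do those of $\eta$, since perfection does not change the \'etale site.

Now $c_1\neq0$, and each non-zero $c_j$ has absolute value $|\zeta|^{-m}$ with $m>0$ prime to $p$. The coefficient of $w^{p^s}$ in $\eta$ is $-\sum_{l\geq0}(c_{p^{s-l}})^{p^l}$. Its non-zero terms have distinct absolute values, so its absolute value is at least $|c_1|^{p^s}$, which is unbounded. But $\eta$ is bounded on $B$, because $\eta^p-\eta$ is. This is a contradiction.
\end{proof}

\begin{definition}
Let $\mathbf B$ be the perfectoid closed unit disc over $C'$, with coordinate $w$. Call $\M$ \emph{negligible} if there are maps $v_1,v_2:\mathbf B\to\widehat H$, an $\alpha\in C'$ with $|\alpha|>1$, and an isomorphism $\M(v_1hv_2)\cong\LL_\psi(\alpha w)\boxtimes\M(h)$ on $\mathbf B\times H^\diamondsuit$.
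\end{definition}

Let $\Av(N)$ be the $!$-pushforward of $\Lambda\boxtimes N$ along $H\times H\to H$, $(w,h)\mapsto wh\sigma_0(w)^{-1}$.

\begin{prop}\label{Pcriterion}
\begin{enumerate}
\item If every translate of $N$ is negligible or isomorphic to an integral translate, then $N$ is steady.
\item If $N$ is steady, then so is $\Av(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
\fbox{1} By Proposition \ref{Pintegral}, it suffices to show $\Psi_\delta(\M)=0$ for negligible $\M$. By smoothness, lift $v_i$ to $\kappa_i\in\K(\mathbf B)$ with $\kappa_i\equiv1\bmod\varpi$ for some pseudo-uniformizer $\varpi$. Then $(m,h)\mapsto(\kappa_1m,v_1hv_2)$ preserves $\mathbf B\times X_\delta$. Base change gives
\[
\LL_\psi(\alpha w)\boxtimes\Psi_\delta(\M)\cong\Lambda\boxtimes\Psi_\delta(\M).
\]
The Artin--Schreier cover defining $\LL_\psi(\alpha w)$ is again a disc, so $R\Gamma(\mathbf B,\LL_\psi(\alpha w))=0$. Pushing forward along $\mathbf B$ gives the claim.

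\fbox{2} The complex $\Psi_\delta(a\Av(N)b)$ is the $!$-pushforward of a complex on $H^\diamondsuit_{C'}\times_CU$ whose fiber at $w$ is $\Psi_\delta(awN\sigma_0(w)^{-1}b)$. By Lemma \ref{Linterval}, that complex is pulled back from $H^\diamondsuit_{C'}$.
\end{proof}

\section{The trace function}\label{Strace}

\begin{center}
\emph{This section proves finiteness, and expresses the trace function as an integral over the graph of Frobenius.}
\end{center}

Let $N$ be constructible on $H_k$, with any morphism $\Phi:\sigma^*N\to N$. Let $f_N$ be its trace function on $H(\F_q)$. Set $\A=S\boxtimes N$. Let $\mathrm{pr}:\T\to Q\times_CU$ be the first projection and set
\[
\mathcal P=R\mathrm{pr}_!(\A\boxtimes\A^*).
\]
By Lemma \ref{Ltubes}(2), the fiber of $\mathcal P$ over $y=[g,b]$ is $\A_y\otimes\Psi_\delta(N^*b^{-1})$. It is constant for $y\in P$ by Proposition \ref{Pintegral}, and for all $y$ if $N^*$ is steady. The class $\cl_\A$ is a section of $\mathcal P$ over $Q\times u_0$. By Lemma \ref{Linterval} it extends uniquely to
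\[
c\in H^0(P\times_CU,\mathcal P).
\]
If $N^*$ is steady, then $c$ extends in the same way to $Q\times_CU$.

Let $\delta\in G(F_r)$. Since $P$ is proper, $c|_{u_1}$ is a compactly supported class. Restrict it to the closed subset $\{(\sigma y,y):y\in X_\delta\}$, and apply $\Phi$ and $\ev$. The result lies in $H^0_c(X_\delta,\omega)$. Let $I_\delta\in\Lambda$ be its integral.

\begin{prop}\label{Plocalterm}
For every $N$, the complex $R\Gamma(X_\delta,\A)$ is perfect and its formation commutes with change of $\Lambda$. The trace $\phi_N(\delta)$ of $\Phi\circ\sigma^*$ on it equals $I_\delta$.
\end{prop}

\begin{proof}
For $0<s<1$, let $X(s)\subset X_\delta$ be the open set where $\dist(\delta,g)<|t|^s$, with $t$ the leg of $g$. These sets are $\sigma$-stable and exhaust $X_\delta$ as $s\to0$. Set $\Omega_s=R\Gamma_c(X(s),\A^*)$.

Since $P\times_CU$ is quasicompact, $c$ comes from a class $c^\epsilon$ defined using $\T_\epsilon$ in place of $\T$. After decreasing $\epsilon$, also $c^\epsilon|_{u_0}=\cl_\A$.

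\fbox{finiteness} Let $s\leq\epsilon$. If $(y,y')\in\T_\epsilon$ and $y\in X(s)$, then $\dist(\delta,y')<|t|^s\leq|t'|^s$, so $y'\in X(s)$. Over $u_1$, where $|t|=|t'|^q$, one even has $y'\in X(qs)$. Thus $c^\epsilon$ defines an element of
\[
H^0(X(s)\times_CU,\A\otimes\Omega_s)=H^0(X(s),\A\otimes\Omega_s)=\Hom(\Omega_s,\Omega_s),
\]
by Lemma \ref{Linterval} and (D2). Computed at $u_0$, it is the identity, by (D3). Computed at $u_1$, it is $j_s\circ\gamma_s$, where $j_s:\Omega_{qs}\to\Omega_s$ is extension by zero and $\gamma_s:\Omega_s\to\Omega_{qs}$ is defined by $c^\epsilon|_{u_1}$.

If $qs\leq\epsilon$, restriction from $X(s)$ to $X(qs)$ gives $\gamma_s\circ j_s=j_{qs}\circ\gamma_{qs}=\mathrm{id}$. So $j_s$ is an isomorphism with inverse $\gamma_s$, and $\Omega_s=R\Gamma_c(X_\delta,\A^*)$. Fix such an $s$.

The set $Z=\{\dist(\delta,g)\leq|t|^{qs}\}$ is closed in $P$, and $X(qs)\subset Z\subset X(s)$. So it lies in a quasicompact open subset of $X(s)$. By (D1), the isomorphism $j_s$ factors through a perfect complex. Hence $\Omega_s$ is perfect, and $R\Gamma(X_\delta,\A)=R\Gamma(X(s),\A)$ is its dual.

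\fbox{trace} Suppose $y\in X_\delta$ and $(\sigma y,y)\in\T_\epsilon$. Since $\dist(\delta,\sigma y)=\dist(\delta,y)^q<\dist(\delta,y)$, the ultrametric inequality gives $\dist(\delta,y)<|t|^\epsilon$. So $y$ and $\sigma y$ lie in $X(q\epsilon)\subset Z$. Therefore $I_\delta$ can be computed from the image of $c^\epsilon|_{u_1}$ in
\[
H^0_c\bigl(Z\times X(qs),\A\boxtimes\A^*\bigr)=H^0\bigl(R\Gamma(Z,\A)\otimes\Omega_{qs}\bigr).
\]
On this group, integration over the graph is $\alpha\otimes\beta\mapsto\langle\Phi\sigma^*\alpha,\beta\rangle$. The class is the image of $\gamma_s=j_s^{-1}$, which is the coevaluation for the perfect pairing between $R\Gamma(X(s),\A)$ and $\Omega_{qs}$. So $I_\delta$ is the trace of $\Phi\circ\sigma^*$.
\end{proof}

\begin{remark}
Increasing $n$ replaces $X_\delta$ by a torsor over it under an open polydisc. So $\phi_\rho$, like $f_\rho$, does not depend on $n$.
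\end{remark}

\section{The excursion operator}\label{Sexcursion}

\subsection{Results of Fargues and Scholze}

Let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve of $F_r$. For a modification of bundles at one leg, write $S(\E,\E')$ for the sheaf obtained by viewing $\E'$ as a point of the Grassmannian of $\E$. Let $h$ and $h'$ be the maps from the Hecke stack that remember $\E$ and $\E'$. The Hecke operator of $V$ is $A\mapsto Rh_*(h'^*A\otimes S)$. With this normalization, uniformizers correspond to geometric Frobenius elements when $G=\mathbf G_m$. I use the following.
\begin{itemize}
\item[(H1)] The convolution dual of $S(\E,\E')$ is $S^*(\E',\E)$, with unit $\cl_S$ and counit $\ev$ \cite[\S VI.8]{FS}.
\item[(H2)] Put $S$ at the leg $t'$ and its dual at the leg $t$. Their convolutions in the two orders are both the fusion product $\mathcal S$. Where the legs are disjoint, the resulting isomorphism is $(-1)^{d_\mu}$ times the tautological one \cite[\S VI.9]{FS}.
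\item[(H3)] The complex $TA=Rh_*(h'^*A\otimes\mathcal S)$ on $\Bun_G\times\Spd C\times\Spd C$ is pulled back from $\Bun_G$, and descent makes $(1,\tau)$ act on it \cite[\S IX.2]{FS}. The operator $z$ is the composite $A\to TA\to TA\to A$ of the unit, $(1,\tau)$ and the counit \cite[\S\S VIII.4, IX.4, IX.5]{FS}.\footnote{To be literally in the setting of \cite{FS}, view $V$ as a direct summand of its induction from $W_{EF_r}$ to $W_{F_r}$.}
\end{itemize}

\subsection{A family of shtukas inside the tube}

Let $Y\subset\T$ be the closed subspace where the two $H$-coordinates are $\sigma(x)$ and $x$. It is open in $(M\times M)|_U\times H^\diamondsuit$. Its points are the triples $(m,m',x)=(g\K,g'\K,x)$ with $\dist(g,g')<1$ and
\begin{equation}\label{Elevel}
\overline{g'}\;\overline g^{\,-1}\,\sigma(x)=x .
\end{equation}
Set $Y_\epsilon=Y\cap\T_\epsilon$. Over $u_0$, the diagonal of $Q$ meets $Y$ in $\Delta_M\times H(\F_q)$. Over $u_1$, the locus $\{m=\sigma m'\}$ in $Y$ is $\coprod_\delta X_\delta$, by Lemma \ref{Ltubes}(3).

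\begin{prop}\label{Pclass}
Let $\Pi$ be a smooth $\Lambda$-representation of $G(F_r)$, let $v\in\Pi^{K_{r,n}}$, and let $l:\Pi\to\Lambda$ be linear. \Assert For each $\epsilon$ there is an $e\in H^0(Y_\epsilon,S^*\boxtimes S)$ such that
\begin{enumerate}
\item over $u_1$, $e$ is the class $\cl_S$ of $\{m=\sigma m'\}$, formed using $\Phi$ and multiplied on $X_\delta$ by $l(\delta v)$;
\item over $u_0$, the integral of $\ev(e)$ over $\Delta_M\times\{\gamma\}$ is $(-1)^{d_\mu}l(z\gamma v)$.
\end{enumerate}
\end{prop}

\begin{proof}
\fbox{a cover} Set $\varpi=t^\epsilon$. Let $\widetilde Y$ classify triples $(g,g',x)$ satisfying \eqref{Elevel} and $g\equiv g'\bmod\varpi$, modulo $(g,g')\sim(g\kappa,g'\kappa)$ for $\kappa\in\K$. By Lemmas \ref{Ltorsor} and \ref{Ldist}, it surjects onto $Y\cap\{\dist\leq|\varpi|\}$. Locally in the v-topology, the fiber is the kernel of reduction of $\K$ modulo $\pi^n[\varpi]$. This is a countable product of compactified closed discs. So pullback is an isomorphism on cohomology, as in \cite[\S VI.4]{FS}, and it suffices to construct $e$ on $\widetilde Y$.

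\fbox{two bundles} Set $\beta=g'g^{-1}$. On the space $\{\pi[t]\neq0\}\subset\Spa W(R^+)$, modify the trivial bundle by the meromorphic frames
\[
\beta_0=1,\qquad\beta_1=g',\qquad\beta_{j+2}=\beta\,\sigma(\beta_j)\qquad(j\in\mathbf Z),
\]
and call the results $\E_j$. Then $\beta_{2j}^{-1}\beta_{2j+1}=\sigma^j(g')$ and $\beta_{2j+2}^{-1}\beta_{2j+1}=\sigma^j(g)$. Locally, the sequence $\E_j$ is eventually constant in both directions. The limits are stable under $\beta\sigma$, so they descend to bundles $\E=\E_{-\infty}$ and $\E'=\E_{\infty}$ on the curve. They are related by a modification at $t$ and $t'$.

Near $\pi=0$ one has $\E=\E_0$. Hence $\E$ is the geometrically trivial bundle attached to the $K_r$-torsor of solutions $\widetilde x\in\G(W(R))$ of $\beta\sigma(\widetilde x)=\widetilde x$ \cite[\S22.6]{SW}. The solutions lifting $x$ form a $K_{r,n}$-torsor.

Near $[t]=0$ one has $\E'=\E_0$. The matrix $(\xi\xi')^{N_0}(\beta-1)$ is divisible by $[\varpi]$, so the product $\iota=\beta\,\sigma(\beta)\,\sigma^2(\beta)\cdots$ converges there. It satisfies $\beta\sigma(\iota)=\iota$, and so it trivializes $\E'$.

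\fbox{the Hecke stack} Cover $U$ by $U_0=\{|t'|<|t|^{1/q}\}$ and $U_1=\{|t'|>|t|\}$. Consider the convolution stacks, which classify $(\E,\E')$ with an intermediate bundle $\E''$. Use the two orders, with the sheaves
\[
S(\E,\E'')\otimes S^*(\E',\E'')\ \text{ over }U_0,\qquad S^*(\E'',\E)\otimes S(\E'',\E')\ \text{ over }U_1 .
\]
Over $U_0\cap U_1$ the legs are disjoint on the curve. So these glue tautologically to a stack $\mathcal H$ over $U$ with a sheaf $\widetilde{\mathcal S}$. By (H2), $\widetilde{\mathcal S}$ pushes forward to $\mathcal S$, by an isomorphism that is the standard one over $U_1$ and $(-1)^{d_\mu}$ times the standard one over $U_0$.

Over $U_0$, the Frobenius translates of the divisor $\xi\xi'$ are disjoint, and near this divisor $(\E,\E')=(\E_0,\E_2)$. Take $\E''=\E_1$ there. Over $U_1$ the same holds for the divisor $\xi\,\sigma(\xi')$, near which $(\E,\E')=(\E_1,\E_3)$. Take $\E''=\E_2$ there. This defines $\widetilde Y\to\mathcal H$. The relative positions are $(g,g')$ over $U_0$ and $(g,\sigma g')$ over $U_1$. Using $\Phi$ in the second case, $\widetilde{\mathcal S}$ pulls back to $S^*\boxtimes S$.

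\fbox{the class} Let $A$ be the extension by zero of $\Pi$ from the stratum of geometrically trivial bundles. A section of $A$ is a $\Pi$-valued function $s$ on trivializations with $s(\iota\delta)=\delta^{-1}s(\iota)$. By (H3), the unit followed by $(1,\tau)$ is a map $A\to TA$ over all of $U$. By adjunction it is a map
\[
h^*A\longrightarrow h'^*A\otimes\widetilde{\mathcal S}
\]
on $\mathcal H$. Pull this back to $\widetilde Y$ and apply it to the section with $s(\widetilde x)=v$. Evaluate the result at $\iota$ and apply $l$. This is $e$.

\fbox{1} The element $(1,\tau)$ acts by pullback along $1\times\sigma$ followed by $\Phi$, and $1\times\sigma$ carries $u_1$ to $u_0$. So over $u_1$ the map is the unit, transported by $\Phi$. By (H1) it is $\cl_S$ on $\{m=\sigma m'\}$, tensored with the identification $\E=\E'$ on that locus.

It remains to compute this identification at a geometric point. By Lang's theorem one can arrange $g=\sigma(g')$ and $\overline{g'}=x$. Then $\widetilde x=g'$ is a solution. Since $g'\equiv\sigma(g')\bmod\varpi$, the sequence $\sigma^j(g')$ converges to some $\delta\in G(F_r)$, and the point lies in $X_\delta$. The product defining $\iota$ telescopes to $g'\delta^{-1}$. So $\widetilde x=\iota\delta$ and $s(\iota)=\delta v$.

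\fbox{2} The locus $\{g=g',\,x=\gamma\}\cong M$ in $\widetilde Y$ lifts $\Delta_M\times\{\gamma\}$. On it $\iota=1$ and $s(\iota)=\gamma v$. It is the whole Schubert variety over which the counit integrates at the trivial bundle. So (H3) gives the value $l(z\gamma v)$, up to the sign from (H2).
\end{proof}

\subsection{The formula for steady complexes}

\begin{theorem}\label{Tsteady}
Let $G$, $\G$, $\mu$ and $p$ be arbitrary. Let $N$ be constructible on $H_k$, with a morphism $\Phi:\sigma^*N\to N$. \Assert If $N^*$ is steady, then $\phi_N=(-1)^{d_\mu}z*f_N$.
\end{theorem}

\begin{proof}
By steadiness, $c$ is defined over $Q\times_CU$. Restrict it to $Y$ and apply $\sigma^*N\otimes N^*\to N\otimes N^*\to\omega_H$. The result has support proper over $Q\times_CU$. In \eqref{Elevel}, $\overline g$ and $\overline{g'}$ range over quasicompact sets, because $P$ is proper. The Lang map is finite, so the same holds for $x$. Thus $Y$ lies over a proper subspace of $Q$, and the result is a class
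\[
c'\in H^0\bigl(U,Rf_!(S\boxtimes S^*\boxtimes\omega_H)\bigr),\qquad f:Y\to U .
\]

Over $u_1$, the integral of $c'$ over $X_\delta$ is $I_\delta$, which is $\phi_N(\delta)$ by Proposition \ref{Plocalterm}. Over $u_0$ one has $c=\cl_S\boxtimes\cl_N$. The image of $\cl_N$ in $H^0_{\{\gamma\}}(H,\omega_H)=\Lambda$ is the Lefschetz--Verdier local term of $\Phi$ at $\gamma\in H(\F_q)$. For Frobenius this is the trace on the stalk \cite[Theorem 2.1.3]{Va}. Hence
\[
c'|_{u_0}=\sum_\gamma f_N(\gamma)\,\cl_S\boxtimes[\gamma].
\]
Since $U$ is quasicompact, $c'$ and this identity both come from some $Y_\epsilon$.

The relative dual of $S\boxtimes S^*\boxtimes\omega_H$ is $S^*\boxtimes S$. So $c'$ pairs with the class $e$ of Proposition \ref{Pclass} to give an element of $H^0(U,\Lambda)=\Lambda$. Evaluating at $u_1$ and at $u_0$ gives
\[
\sum_{\delta\in G(F_r)/K_{r,n}}\phi_N(\delta)\,l(\delta v)=(-1)^{d_\mu}\sum_{\gamma\in H(\F_q)}f_N(\gamma)\,l(z\gamma v).
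\]
Take $\Pi=C_c(G(F_r)/K_{r,n},\Lambda)$, let $v$ be the characteristic function of $K_{r,n}$, and let $l$ be evaluation at an arbitrary point.
\end{proof}

\section{Types give steady complexes}\label{Stypes}

\begin{center}
\emph{This section verifies the criterion of Proposition \ref{Pcriterion}. It does not involve $\mu$ or $\tau$.}
\end{center}

Moy--Prasad groups are taken over $\breve F$ and regarded, for $n$ large, as perfect algebraic subgroups of $H$. Let $x$ be a point of the building over $F$ whose parahoric is contained in $\G$.

\subsection{The characters}

Suppose that $G$ splits over a tame extension. Let $s$ be the first positive jump of the filtration at $x$. An \emph{epipelagic character} of $G(F)_{x,0+}$ is $\psi\circ\Xi$, where $\Xi$ is a linear form on $G_{x,s}/G_{x,s+}$ with closed orbit and finite stabilizer under $G_{x,0}/G_{x,0+}$ \cite{RY}.

A \emph{Yu character} is built from the following data.
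\begin{itemize}
\item A sequence $G^0\subsetneq\dots\subsetneq G^d=G$ of tame twisted Levi subgroups, with $x$ in the building of $G^0$.
\item Numbers $0<r_0<\dots<r_d$. Set $s_i=r_i/2$.
\item Characters $\eta_i$ of $D^i(F)/D^i(F)_{r_i+}$, where $D^i=G^i/G^i_{\mathrm{der}}$.
\end{itemize}
For $i<d$, the character $\eta_i$ must be generic. This means that in depth $r_i$ it is $\psi\circ\Xi_i$, for some $\Xi_i\in\mathrm{Lie}(D^i)^*$ such that $\Xi_i(H_\alpha)$ has valuation $-r_i$ for every root $\alpha$ of $G^{i+1}$ outside $G^i$.

At a point $y$ of the building of $G^0$ over $\breve F$, use Yu's groups \cite[\S\S2--4]{Yu}
\begin{gather*}
J^{i+1}=(G^i,G^{i+1})_{y,(r_i,s_i)},\qquad J^{i+1}_+=(G^i,G^{i+1})_{y,(r_i,s_i+)},\\
J^{i+1}_{++}=(G^i,G^{i+1})_{y,(r_i+,s_i+)},\\
\sK_y=G^0_{y,0}J^1\cdots J^d,\qquad\sK_y^+=G^0_{y,0+}J^1_+\cdots J^d_+ .
\end{gather*}
Let $\nu_i:G^i_{y,0}G_{y,s_i+}\to D^i_0/D^i_{r_i+}$ be the homomorphism that extends the projection and kills $(G^i,G)_{y,(r_i+,s_i+)}$. The Yu character is $\theta=\prod\eta_i\circ\nu_i$, on the rational points of $\sK_x^+$. Let $\Theta_y$ be the tensor product of the pullbacks under the $\nu_i$ of the Lang sheaves of the $\eta_i$. It is a multiplicative local system on $G^0_{y,0}\sK_y^+$, and $\Theta_x|_{\sK_x^+}$ is the Lang sheaf of $\theta$.

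Write $\mathfrak g^i_s=G^i_{y,s}/G^i_{y,s+}$ for $s>0$ and $\overline G{}^i=G^i_{y,0}/G^i_{y,0+}$. Extend $\Xi_i$ by zero on the root spaces outside $G^i$. Three facts are needed.
\begin{itemize}
\item[(Y1)] $[G^i_{y,0+},J^{i+1}]$ and $[J^{i+1},J^{i+1}_+]$ lie in $J^{i+1}_{++}$. The map $\nu_j$ kills $J^{i+1}_+$ if $j<i$, kills $J^{i+1}_{++}$ if $j=i$, and kills commutators of $G^{i+1}_{y,0}$ if $j>i$. Hence $\sK_y$ normalizes $\sK_y^+$ and fixes each $\nu_j|_{\sK_y^+}$.
\item[(Y2)] For $0<s<r_i$, the form $\Xi_i([\,,])$ is a perfect pairing between $\mathfrak g^{i+1}_s/\mathfrak g^i_s$ and $\mathfrak g^{i+1}_{r_i-s}/\mathfrak g^i_{r_i-s}$.
\item[(Y3)] The orbit map $\overline G{}^{i+1}/\overline G{}^i\to(\mathfrak g^{i+1}_{r_i})^*$ of $\Xi_i$ is finite.
\end{itemize}
Over a tame splitting field, (Y1) follows from Chevalley's commutator relations. The pairing in (Y2) is diagonal with entries $\Xi_i(H_\alpha)$. In (Y3), the orbit is closed because a maximal torus fixes $\Xi_i$, and the root groups that fix $\Xi_i$ are exactly those of $G^i$. These statements descend because the Galois group over $\breve F$ has order prime to $p$. For (Y3), use that the fixed locus of this group in the homogeneous space is smooth, and that its components are orbits.

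Let $T\subset G^0$ be a maximal $\breve F$-split torus whose apartment contains $x$. Choose a cocharacter $\lambda$ of $T$ that pairs non-trivially with every non-zero weight of $T$ on $\mathrm{Lie}(G)$. From now on, $y=x+\varepsilon\lambda$ with $\varepsilon>0$ small. In each Moy--Prasad quotient at $x$, the groups at $y$ of depth $s$ and $s+$ cut out the parts where $\lambda\geq0$ and $\lambda>0$. In particular $\sK_x^+\subset\sK_y^+\subset\sK_y\subset\sK_x$, and $\Theta_y$ restricts to $\Theta_x$ on $\sK_x^+$. Set
\[
J=G^0_{y,0}\,\sK_y^+,\qquad\chi=\chi_0\otimes\Theta_y,
\]
where $\chi_0$ is any Kummer sheaf on the torus $J/\sK_y^+$. By the choice of $\lambda$, this torus acts trivially on each $J^{i+1}/J^{i+1}_{++}$. Together with (Y1), this shows that $\sK_y$ normalizes $(J,\chi)$.

The depth-zero case is $d=0$, $\eta_0=1$. Then $J$ is an Iwahori subgroup and no tameness is needed. In the epipelagic case, let $J=G_{x,0+}$ and $\chi=\LL_\psi(\Xi)$. In all cases $\chi_J$ denotes the extension of $\chi$ by zero to $H$.

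\subsection{Translates}

\begin{prop}\label{Ptypesteady}
Every translate of $\chi_J\otimes\Lambda$ is negligible or isomorphic to an integral translate.
\end{prop}

\begin{proof}
Let $\M=a\chi_Jb$ be a translate that is not negligible. Integral translation preserves negligibility, so integral factors may be discarded at any time.

The test families $u:\mathbf B\to\widehat H$ are all of one kind. Take a line over $k$ in a Moy--Prasad quotient, lift it to a morphism from the affine line that sends $0$ to $1$, and restrict to a closed disc of radius slightly less than $1$. Local systems defined over $k$ are trivial on such a family. If a linear form $\xi_0$ over $C'$ is not integral, then for a suitable line $\LL_\psi(\xi_0(u))$ is $\LL_\psi(\alpha w)$ with $|\alpha|>1$. If $a^{-1}ua\in J$, then left translation by $u$ multiplies $\M$ by $\chi(a^{-1}ua)$.

\fbox{left factor} Since $H/G_{y,0}$ is projective, assume $a\in G_{y,0}(C')$. Suppose inductively that $a\in G^{i+1}_{y,0}(C')$. For $u$ in $G^{i+1}_{y,r_i}$, (Y1) gives
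\[
\chi(a^{-1}ua)\cong\LL_\psi\bigl((a\Xi_i)(u)\bigr).
\]
So $a\Xi_i$ is integral. By (Y3), one may then assume $a=a_1a_0$ with $a_0\in G^i_{y,0}(C')$ and $a_1\in G^{i+1}_{y,s}(C')$ for some $s>0$.

If $s<s_i$, take $u$ in $(G^i,G^{i+1})_{y,(r_i,r_i-s)}\subset J^{i+1}_+$. Then
\[
\chi(a^{-1}ua)\cong\LL_\psi\bigl(\Xi_i([u,a_1])\bigr).
\]
By (Y2), the image of $a_1$ in $\mathfrak g^{i+1}_s/\mathfrak g^i_s$ is integral, so $s$ can be increased. After finitely many steps $a=a_0v$, with a new $a_0\in G^i_{y,0}(C')$ and $v\in J^{i+1}(C')$. Since $v$ normalizes $(J,\chi)$, it can be absorbed into $b$. The induction ends with $a\in G^0_{y,0}(C')\subset J(C')$, so one may assume $a=1$.

\fbox{right factor} Apply the same argument on the right, moving the factors $v$ to the left. It reduces to the case $\M=v\chi_J$ with $v\in\sK_y(C')$.

\fbox{middle} Let $v_i$ be the component of $v$ in $J^{i+1}/J^{i+1}_+$. Conjugation by a family $u$ in $J^{i+1}$ multiplies $\M$ by $\LL_\psi(\Xi_i([u,v_i]))$. By (Y2), each $v_i$ is integral. So $\M$ is an integral translate.

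In the epipelagic case only the first step is needed on each side, and the analogue of (Y3) is the hypothesis on $\Xi$.
\end{proof}

\subsection{Lang sheaves}

\begin{prop}\label{Poccurs}
Let $\rho$ be irreducible of semisimple type. \Assert There is a pair $(J,\chi)$ as above, up to conjugation by $H(k)$, such that a shift of $L_\rho$ is a direct summand of $\Av(\chi_J)\otimes\Ql$.
\end{prop}

\begin{proof}
Use $\Ql$-coefficients. By Lang's theorem, the quotient stack of $H$ by $\sigma_0$-conjugation is the classifying stack of $H(\F_{q_0})$. By base change, $\Av(\chi_J)$ is the Lang sheaf of a complex of representations in which $\rho$ has multiplicity space $R\Gamma_c(J,\chi\otimes L_\rho^\vee)$. So the goal is to make this space non-zero.

In the epipelagic case it is non-zero because $\chi$ is a summand of $L_\rho|_J$. In the other cases, the same reason gives
\[
\Omega:=R\Gamma_c(\sK_x^+,\Theta_x\otimes L_\rho^\vee)\neq0 .
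\]

\fbox{unipotent part} Let $\sK_x'$ be the unipotent radical of $\sK_x$. Then $\overline G=\sK_x/\sK_x'$ is reductive. By (Y1) and (Y2), $\mathsf V=\sK_x'/\sK_x^+$ is a symplectic space, and $\Theta_x$ of a commutator is $\LL_\psi$ of the symplectic form. The images of $\sK_y$ and $\sK_y^+$ in $\overline G$ are a Borel subgroup $B$ and its unipotent radical $B^+$. The intersections of these two groups with $\sK_x'$ have images $\mathsf V_{\geq0}$ and $\mathsf V_{>0}=\mathsf V_{\geq0}^\perp$ in $\mathsf V$.

On $\mathsf Z=\sK_x\times^{\sK_y}\sK_y^+$, consider the sheaf $(a,j)\mapsto\Theta_y(j)\otimes L_\rho^\vee(aja^{-1})$. Let $A$ be its $!$-pushforward to the Springer resolution $\overline G\times^BB^+$, and let $i$ be the inclusion of the zero section $\overline G/B$.

Over the base point of $\overline G/B$, use the coordinates $a\in\mathsf V/\mathsf V_{\geq0}$ and $j'=aja^{-1}$. The sheaf depends on $a$ through $\LL_\psi$ of the pairing of $a$ with the image of $j'$ in $\mathsf V_{>0}$. Integration over $a$ therefore kills the locus $j'\notin\sK_x^+$. The same holds over every point of $\overline G/B$. The remaining locus is $\sK_x/\sK_y\times\sK_x^+$, where the sheaf comes from the second factor. Since $\sK_x/\sK_y\to\overline G/B$ is an affine bundle, $i^*A$ is a shift of the constant complex $\Omega$.

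Let $m=\dim\overline G/B$. The Gysin map followed by restriction,
\[
R\Gamma(\overline G/B,i^*A)[-2m](-m)\longrightarrow R\Gamma_c(\overline G\times^BB^+,A)\longrightarrow R\Gamma(\overline G/B,i^*A),
\]
is cup product with the Euler class of the normal bundle. Up to sign, the degree of that class is the order of the Weyl group of $\overline G$. So the middle term is non-zero. Hence some fiber of $\mathsf Z\to\sK_x/\sK_y$ has non-zero cohomology. After conjugating $(J,\Theta_y)$ by an element of $\sK_x(k)$, this says $R\Gamma_c(\sK_y^+,\Theta_y\otimes L_\rho^\vee)\neq0$.

\fbox{torus part} The $!$-pushforward of $\Theta_y\otimes L_\rho^\vee$ to the torus $J/\sK_y^+$ is therefore non-zero. A non-zero constructible complex on a torus has non-zero compactly supported cohomology after some Kummer twist \cite[Proposition 3.4.6]{GL}. Take that twist as $\chi_0$.
\end{proof}

\section{Proof of the Main Theorem}\label{Sproof}

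\fbox{1} Apply Proposition \ref{Plocalterm} to a lattice in $L_\rho$ modulo powers of $\ell$, and pass to the limit.

\fbox{2} Both sides of \eqref{Emain} are additive, so assume that $\rho$ is irreducible. Its dual also has semisimple type. Let $(J,\chi)$ be the pair given by Proposition \ref{Poccurs} for $\rho^\vee$, and set $N=\Av(\chi_J)^*$, with coefficients in $\mathcal O$. A shift of $L_\rho$ is a direct summand of $N\otimes\Ql$. Extend the Frobenius structure $\sigma^*L_\rho\to L_\rho$ by zero and multiply by a power of $\ell$, to get $\Phi:\sigma^*N\to N$. Then $(\phi_N,f_N)$ is a non-zero scalar multiple of $(\phi_\rho,f_\rho)$.

By Propositions \ref{Ptypesteady} and \ref{Pcriterion}, $N^*\otimes\Lambda$ is steady for every $\Lambda$. The operator $z$ is defined over $\mathcal O$. So Theorem \ref{Tsteady} gives $\phi_N=(-1)^{d_\mu}z*f_N$ modulo every power of $\ell$, which proves \eqref{Emain}. Centrality follows because $z$ commutes with convolution on both sides.

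\fbox{3} For the regular representation $\rho_n$ of $H(\F_{q_0})$, the function $f_{\rho_n}$ is $|H(\F_{q_0})|$ times the characteristic function of $K_{1,n}$. If $K$ has volume $1$, then $z*f_{\rho_n}$ converges to the invariant distribution $z$. By Lemma \ref{Ltubes}(3), all the $\phi_{\rho_n}$ are supported in one compact set.

Suppose that \eqref{Emain} holds for infinitely many $n$. Then the support of $z$ is compact and stable under conjugation. An element with bounded conjugacy class commutes with every split torus, as one sees by decomposing its matrix into weight components. Since $G$ is split, such an element is central. Hence the scalar by which $z$ acts on an irreducible representation depends only on the central character.

On the other hand, the parameters of \cite{FS} are compatible with class field theory and parabolic induction \cite[Theorem I.9.6]{FS}. So $z$ acts by $\tr(s\mid V)$ on the unramified principal series with Satake parameter $s$. As $s$ varies in a maximal torus of $\widehat G_{\mathrm{der}}$, the central character is constant. The trace is not, because $\mu$ is not central. This is a contradiction. \qed

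\begin{proof}[Proof of the Corollary]
By Fintzen's theorem \cite[Theorem 7.12]{Fi}, $\Pi$ contains one of the types of Kim and Yu \cite{KY}. It therefore contains the character of $\sK_x^+$ attached to the datum of that type. This character only involves the restrictions to $G^i(F)_{x,0+}$ of the characters in the datum. Because $p\nmid|\pi_1(G^i_{\mathrm{der}})|$, these restrictions come from characters of $D^i(F)$ of the same depth \cite[\S3.5]{Ka}. So $\Pi$ contains $\theta^{-1}$ for a Yu character $\theta$.

Let $\G$ be the parahoric of $x$ and let $\rho$ be the induction of $\theta$ to $K$. It has semisimple type, by Frobenius reciprocity. I claim that $f_\rho=\tr\rho$. Let $K_+$ be the group of rational points of $\sK_x^+$. By definition, $f_\rho(\gamma)$ is the sum of $\theta(w^{-1}\gamma w)$ over the cosets $wK_+$ with $w\sigma_0(w)^{-1}=\gamma$ and $w^{-1}\gamma w\in K_+$. By Lang's theorem for $\sK_x^+$, these correspond bijectively to the $a\in K/K_+$ with $a^{-1}\gamma a\in K_+$, through $w\in a\sK_x^+$. The $\nu_i$ have commutative targets, so $\theta(w^{-1}\gamma w)=\theta(a^{-1}\gamma a)$. This proves the claim.

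Since $\Pi$ contains a constituent of $\rho^\vee$, it follows that $\Pi(f_\rho)\neq0$. The formula for $\Pi(\phi_\rho)$ is \eqref{Emain}. The two-sided ideal generated by all these $f_\rho$ annihilates no irreducible smooth representation, so it is the whole of $C_c^\infty(G(F))$. The last assertion follows from \eqref{Emain}.
\end{proof}

\end{document}
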